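\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Far}{\mathrm{Far}}
\newcommand{\Near}{\mathrm{Near}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\res}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

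\begin{document}
\title[Approximate counting up to the AT line]{Approximate Counting for Spin Glasses up to the de Almeida--Thouless Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We approximate the partition function $Z_N$ of the Gaussian Sherrington--Kirkpatrick (SK) model at every temperature and homogeneous external field strictly on the replica symmetric side of the de Almeida--Thouless line. The algorithm is deterministic. It returns $\log Z_N$ within additive error $\eps$, with probability at least $1-\delta$ over the disorder, and its cost is polynomial jointly in $N$, $1/\eps$ and $1/\delta$. Earlier expansion algorithms required $\beta<1$ and a field of size $O(N^{-1/4})$. We locate a TAP point using $O(\log N)$ matrix--vector products, expand in Hermite polynomials of the disorder not yet examined, and sum the expansion by replacing all but a few spins with Gaussian variables. In weak fields, the method also covers all finite Gaussian mixed $p$-spin models, pair interactions included, up to the static transition.
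\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction and main results}

The Parisi formula determines the partition function of a mean-field spin glass up to a factor $e^{o(N)}$. Computing it up to a factor $1+\eps$, for a given sample of the disorder, is a much finer problem. At zero field and high temperature this is now possible in polynomial time \cite{HLMM26,SZ26}. Wu \cite{Wu26} allows a weak field $|h|=O(N^{-1/4})$ below the second-moment threshold, which for SK means $\beta<1$.

These algorithms divide $Z_N$ by an explicit factor and expand a remainder of order one. In a constant field, $\log Z_N$ has fluctuations of order $\sqrt N$, and that normalization no longer works. The replica symmetric phase, on the other hand, then extends to arbitrarily low temperatures. Its boundary was predicted by de Almeida and Thouless \cite{AT78} and confirmed recently \cite{Lop26,KN26}. We show that approximate counting is efficient in the whole interior of this phase.

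\subsection{Definitions}

Write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. The overlap of $\sigma,\sigma'\in\{-1,1\}^N$ is $R=\sigma\cdot\sigma'/N$. Let $J$ be a GOE matrix: it is symmetric, and its entries on and above the diagonal are independent centered Gaussians, with variance $2/N$ on the diagonal and $1/N$ elsewhere. For $\beta\ge0$ and $h\in\R$, set
\[
Z_N=\sum_{\sigma\in\{-1,1\}^N}\exp\{\beta H_N(\sigma)+h\,\one\cdot\sigma\}.
\]

The SK model has $H_N(\sigma)=\frac12\sigma\cdot J\sigma$. Let $z$ be a standard Gaussian. For $h\ne0$, let $q$ be the unique solution of $q=\E\tanh^2(h+\beta\sqrt q\,z)$, and for $h=0$ let $q=0$. The \emph{strict AT region} is
\[
\mathcal A=\{(\beta,h):\alpha<1\},\qquad \alpha=\beta^2\,\E\sech^4(h+\beta\sqrt q\,z).
\]
It contains the strip $[0,1)\times\R$ and points with arbitrarily large $\beta$.

A mixed model is specified by a finite set $\mathcal P\subseteq\{2,3,\dots\}$ and coefficients $a_p>0$. Its Hamiltonian is $H_N=\sum_{p\in\mathcal P}a_pH_{N,p}$, where $H_{N,2}$ is the SK Hamiltonian and
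\[
H_{N,p}(\sigma)=N^{-(p-1)/2}\sum_{I\subseteq[N],\,|I|=p}J_I\prod_{i\in I}\sigma_i\qquad(p\ge3),
\]
with independent standard Gaussians $J_I$. The covariance of $H_N$ is $N\xi(R)+O(1)$, where $\xi(s)=\sum_pa_p^2s^p/p!$. The static threshold is
\[
\beta_{\rm c}=\sup\Big\{\beta:\ \beta^2\xi''(0)\le1,\quad N^{-1}\E\log Z_N\to\log2+\tfrac12\beta^2\xi(1)\text{ at }h=0\Big\}.
\]
The first condition is the AT condition at zero field, which is necessary for replica symmetry \cite{JT17}. The second-moment threshold $\beta_{\rm f}$ of \cite{Wu26} is at most $\beta_{\rm c}$.

\subsection{Approximate counting problem}

Given the disorder, $(\beta,h)$ and $\eps,\delta\in(0,1)$, we want a number $\widehat L$ such that
\begin{equation}\label{eq:goal}
\pr\big(|\widehat L-\log Z_N|>\eps\big)\le\delta .
\end{equation}
As in \cite{HLMM26,Wu26}, arithmetic, comparisons and elementary functions of real numbers have unit cost. An algorithm may use finitely many constants that depend on the parameter range.

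\subsection{Main results}

\begin{theorem}\label{thm:sk}
For every compact set $\mathcal K\subset\mathcal A$ there are a constant $C$ and a deterministic algorithm with the following property. For the SK model with any $N\ge1$, $(\beta,h)\in\mathcal K$ and $\eps,\delta\in(0,1)$, the output satisfies \eqref{eq:goal}, and the number of operations is at most $C(N/\eps\delta)^C$ on every input.
\end{theorem}

The set $\mathcal K$ may meet the axis $h=0$. Thus the theorem covers zero, weak and constant fields, and all intermediate scales, with uniform constants.

\begin{theorem}\label{thm:mixed}
Fix a mixed model, $\beta_0<\beta_{\rm c}$ and $h_0>0$. The conclusion of Theorem~\ref{thm:sk} holds for this model in the range $0\le\beta\le\beta_0$, $|h|\le h_0N^{-1/4}$.
\end{theorem}

\begin{remark}[Consequences]\rm
(i) Fix $s>0$, and apply either theorem with $\eps=2^{-k}$ and $\delta=N^{-s}2^{-k}$ for all $k\ge1$. Outside one event of probability $N^{-s}$, we obtain an approximation scheme that is correct for every $\eps$ and costs $\mathrm{poly}(N,1/\eps)$.

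(ii) The diagonal of $J$ only shifts $\log Z_N$ by a multiple of $\tr J$. If the input has no diagonal, as in \cite{Wu26}, we draw one and subtract the shift. The algorithm then uses $N$ Gaussian random numbers and no other randomness.
\end{remark}

\begin{remark}[Scope]\rm
Our proofs need Gaussian disorder, so the non-Gaussian cases of \cite{Wu26} are not superseded. We do not treat the AT line itself, constant fields for $p\ge3$, or bit complexity. The event of success may depend on $(\beta,h)$.
\end{remark}

\subsection{The algorithm}

We describe the SK case. For $m\in(-1,1)^N$, put $\chi_m=1-|m|^2/N$, $D(m)=\diag(1-m_i^2)$ and $\Psi(m)=\sum_i\sum_\pm\frac{1\pm m_i}2\log\frac{1\pm m_i}2$. The TAP free energy \cite{TAP77} is
\[
F(m)=\tfrac\beta2\,m\cdot Jm+h\,\one\cdot m-\Psi(m)+\tfrac14N\beta^2\chi_m^2 .
\]
Since $Z_N$ is even in $h$, assume $h\ge0$. We cover $\mathcal K$ by finitely many small neighborhoods of \emph{reference points}. At the reference point $(\bar\beta,\bar h)$, with its value of $q$, Bolthausen's iteration \cite{Bol14} starts from $m^{[0]}=0$ and $m^{[1]}=\sqrt q\,\one$. It continues by
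\begin{equation}\label{eq:amp}
y^{[k+1]}=\bar h\one+\bar\beta Jm^{[k]}-\bar\beta^2(1-q)m^{[k-1]},\qquad m^{[k+1]}=\tanh y^{[k+1]}.
\end{equation}
After a constant number $t$ of steps we switch to an ascent on $F$ with a constant step size $\tau$:
\begin{equation}\label{eq:ascent}
y^0=y^{[t]},\qquad m^k=\tanh y^k,\qquad y^{k+1}=y^k+\tau\nabla F(m^k).
\end{equation}

\begin{algorithm}[ht]
\caption{\textsc{LogApprox} for the SK model}\label{alg}
\begin{algorithmic}[1]
\State Set $\Lambda=\log(N/\eps\delta)$. If $N<N_0$ or $\Lambda\ge\kappa N$, compute $\log Z_N$ by enumeration and stop.
\State Choose a reference point near $(\beta,h)$. Run \eqref{eq:amp} up to $m^{[t]}$ and \eqref{eq:ascent} up to $m=m^\ell$, where $\ell=O(\log N)$.
\State Form the polynomial $U$ in \eqref{eq:U} and the cutoffs $d,n,b$ in \eqref{eq:cutoffs}.
\State Compute $T=\sum_{j\le d}Y_{j,b}(\mathsf p_n(U))$, defined by \eqref{eq:euler} and \eqref{eq:hybrid}.
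\State Return $F(m)+\log T$ if $T>0$, and $F(m)$ otherwise.
\end{algorithmic}
\end{algorithm}

\subsection{Ideas of the proof}

\emph{Centering.} The point $m$ is found by applying $J$ to $O(\log N)$ vectors, so $J$ is still a GOE matrix on their orthogonal complement. The ratio $Z_Ne^{-F(m)}$ is a partition function for this remaining disorder, with a weight $e^U$ that depends on only $O(\log N)$ linear forms in the spins. Losing a constant factor for each linear form is therefore affordable. The condition $\alpha<1$ gives the required stability of the quadratic part of $U$.

\emph{Truncation.} We use the second moment method only for pairs with overlap near $q$, where it again needs just $\alpha<1$. Other pairs have exponentially small Gibbs weight by \cite{KN26}. Transferring this fact to a planted model shows that they do not affect the Hermite terms of low degree. Degree $d=O(\Lambda)$ then suffices.

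\emph{Summation.} If the spins seen by the remaining disorder were Gaussian, each Hermite term would be a coefficient of an explicit generating function. We restore the true spins by inclusion--exclusion over sets of sites. Each restored site gains a power of $d/N$, so $e^{O(d)}$ sets are enough.

\subsection{Related work}

Bencs, Huang, Lee, Liu and Regts \cite{BHL25} gave quasi-polynomial algorithms at zero field below the second-moment threshold. Harbuzova, Lepsveridze, Majid and Moitra \cite{HLMM26} made the cost polynomial, for all finite mixtures, by color coding the expansion of \cite{ALR87}. Schmidhuber and Zlokapa \cite{SZ26} treat zero-field SK with $\beta<1$. Using a Hermite expansion and overlap concentration, they also reach $\beta_{\rm c}$ at zero field for mixtures without pair interactions. Their guarantees are for fixed inverse polynomial accuracy and include bit complexity. Theorem~\ref{thm:mixed} extends this range to mixtures with pair interactions and to weak fields, with a jointly polynomial cost.

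Sampling provides another route to counting. It is efficient for zero-field SK throughout $\beta<1$ \cite{OAI26,HLY26,DHMR26}. With a field, efficient samplers are known up to slightly above $\beta=1/2$ \cite{Wang26,BLO26} and for sufficiently strong fields \cite{BAR26,KSTZ26}. We know of no earlier polynomial-time counting algorithm, randomized or not, for all of $\mathcal A$.

Several ideas below are borrowed. From \cite{Wu26} we take inclusion--exclusion over small sets of sites, and the plan of combining a mean-square bound with a lower tail bound. Conditioning on \eqref{eq:amp} is due to Bolthausen \cite{Bol14,Bol19}, and the resulting second moment method was refined in \cite{BY22}. Following message passing by a local ascent comes from \cite{CFM23}. Local concavity of TAP functionals is studied in \cite{Cel24,GSS22}, and our analysis of \eqref{eq:ascent} adapts \cite{LFN18}. Truncating moments to typical overlaps and passing to a planted model are established techniques; see \cite{AC08,HMP26}. The lower tail argument is Talagrand's \cite{Tal03}.

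Throughout, $C$ and $c$ are positive constants that may change between lines, and $N$ is large. We use Gaussian concentration and isoperimetry, and Talagrand's concentration inequality for convex Lipschitz functions \cite{Led01}.

\section{Hermite expansion and second moment estimates}\label{sec:hermite}

\subsection{Expansion and orthogonality}

Let $\nu$ be a probability measure on a finite set. The symbol $\E_\nu$ averages over independent samples $x,x'$ from $\nu$, and a prime on a function means evaluation at $x'$. Let $X(x)=\theta(x)\cdot\sg$, where $\sg$ is a standard Gaussian vector. Assume that the covariance $\Gamma(x,x')=\theta(x)\cdot\theta(x')$ satisfies $|\Gamma|\le C_0N$. Define $w_j$ and $w$ by
\[
e^{\lambda X(x)-\lambda^2\Gamma(x,x)/2}=\sum_{j\ge0}\lambda^jw_j(x),\qquad w=\sum_{j\ge0}w_j .
\]
Comparing coefficients gives
\begin{equation}\label{eq:orth}
\E\,w_j(x)w_k(x')=\one_{j=k}\,\Gamma(x,x')^j/j! .
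\end{equation}
For a nonrandom function $f$, put $Y(f)=\E_\nu[fw]$ and $Y_j(f)=\E_\nu[fw_j]$. We write $\|\cdot\|_2$ for the $L^2$ norm over $\sg$.

The \emph{planted law} $\pr^*$ has density $Y(1)$ with respect to $\pr$. It is obtained by drawing $x^*\sim\nu$ and adding $\Gamma(x,x^*)$ to $X(x)$.

\begin{lemma}\label{lem:transfer}
Suppose that $f=f(\sg)$ satisfies $\pr^*(|f-M|>sN)\le Ce^{-c_fs^2N}$ for some $M$ and all $s>0$. Fix $s>0$ and $\rho\le c_fs^2/8$. If $\pr(f\le f_0,\ Y(1)\ge e^{-\rho N})\ge1/2$, then $\pr^*(f>f_0+sN)\le Ce^{-c_fs^2N/4}$.
\end{lemma}
\begin{proof}
We have $\pr^*(f\le f_0)\ge e^{-\rho N}/2>Ce^{-c_fs^2N/4}$. This forces $M\le f_0+sN/2$.
\end{proof}

\subsection{The degree tail}

Fix a weight $g\ge0$ and a set $\cN$ of \emph{near pairs}. Put $\Far=\E_\nu[gg'ww'\one_{\cN^c}]$. We will verify the following conditions, with constants $c_*,\eps_0,C_0>0$.
\begin{itemize}
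\item[(H1)] $\E_\nu g\ge N^{-C_0}$ and $\max g\le e^{c_*N/16}$.
\item[(H2)] $\E_\nu[gg'e^{(1+\eps_0)|\Gamma|}\one_\cN]\le N^{C_0}$ and $\nu^{\otimes2}(\cN^c)\le e^{-c_*N}$.
\item[(H3)] The event $\cE=\{\Far\le e^{-c_*N}\}$ satisfies $\pr^*(\cE^c)\le e^{-c_*N}$.
\end{itemize}
They allow $\E Y(g)^2$ to be exponentially large.

\begin{proposition}\label{prop:degree}
Under {\rm(H1)--(H3)}, for $1\le d\le cN$,
\[
\Big\|Y(g)\one_\cE-\sum_{j\le d}Y_j(g)\Big\|_2^2\le N^{C_0}(1+\eps_0)^{-d}+e^{-cN}.
\]
\end{proposition}
\begin{proof}
Write $Y=Y(g)$ and $Y_{\le}=\sum_{j\le d}Y_j(g)$. By \eqref{eq:orth}, $\E YY_\le=\E Y_\le^2$. The left side therefore equals
\[
\E[Y^2\one_\cE]-\E Y_\le^2+2\,\E[YY_\le\one_{\cE^c}].
\]
Let $\Theta$ denote a bound of the form $(CN/d)^{Cd}$. It is at most $e^{c_*N/16}$ when $d\le cN$. Splitting into near and far pairs gives
\begin{align*}
\E[Y^2\one_\cE]&\le\E_\nu[gg'e^\Gamma\one_\cN]+e^{-c_*N},\\
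\E Y_\le^2&\ge\E_\nu\Big[gg'\one_\cN\sum_{j\le d}\Gamma^j/j!\Big]-\Theta e^{-7c_*N/8}.
\end{align*}
The two main terms differ by at most $N^{C_0}(1+\eps_0)^{-d}$, because $\sum_{j>d}|\Gamma|^j/j!\le(1+\eps_0)^{-d}e^{(1+\eps_0)|\Gamma|}$.

Planting replaces $w_j(x)$ by $\sum_{i\le j}w_i(x)\Gamma(x,x^*)^{j-i}/(j-i)!$. Hence $(\E^*Y_\le^2)^{1/2}\le\Theta\max g$. Since $Y\le Y(1)\max g$, the Cauchy--Schwarz inequality yields
\[
|\E[YY_\le\one_{\cE^c}]|\le\Theta(\max g)^2\,\pr^*(\cE^c)^{1/2}\le e^{-c_*N/4}.\qedhere
\]
\end{proof}

\section{Centering the SK model}\label{sec:center}

In this section and the next, fix a reference point $(\bar\beta,\bar h)\in\mathcal A$ with $\bar h\ge0$. The symbols $q$ and $\alpha$ refer to this point. Put $\chi=1-q$ and
\[
\varphi=\E\log2\cosh(\bar h+\bar\beta\sqrt q\,z)+\bar\beta^2\chi^2/4 .
\]
The actual parameters satisfy $|\beta-\bar\beta|+|h-\bar h|\le\varrho$, where $\varrho\le1$ will be chosen small.

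\subsection{Known results on the Gibbs measure}

\begin{proposition}\label{prop:inputs}
Let $\bar G$ be the Gibbs measure at the reference point, and let $\bar\sigma$ be its mean.
\begin{itemize}
\item[(a)] At the reference point, $N^{-1}\log Z_N\to\varphi$ in probability.
\item[(b)] For each $\eta>0$ there is $c>0$ such that $\bar G^{\otimes2}(|R-q|>\eta)\le e^{-cN}$ with probability tending to one.
\item[(c)] $\lim_{t\to\infty}\limsup_{N\to\infty}N^{-1}\E|\bar\sigma-m^{[t]}|^2=0$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose $\bar\beta,\bar h>0$. Kusuoka and Nakajima \cite[Theorem 1.1]{KN26} prove that $|N^{-1}\E\log Z_N-\varphi|$ and the annealed Gibbs average of $(R-q)^2$ are $O(1/N)$, locally uniformly in the strict AT region. They also prove $\E\,\bar G^{\otimes2}(|R-q|\ge\eta)\le C_\eta e^{-c_\eta N}$ \cite[Sections 1.3 and 3]{KN26}. These bounds give (a) and (b).

Chen and Tang \cite[Theorem 3]{CT21} prove (c) whenever the annealed Gibbs average of $(R-q)^2$ tends to zero uniformly for inverse temperatures in a left neighborhood of $\bar\beta$. The preceding bound supplies this hypothesis. Their iteration omits the diagonal of $J$ and has $|m^{[k]}|^2/N$ in place of $q$. For fixed $k$ this changes $m^{[k]}$ by $o(\sqrt N)$, since the diagonal has norm $o(1)$ and $|m^{[k]}|^2/N\to q$ by \eqref{eq:se} below.

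If $\bar\beta=0$, then $\bar G$ is a product measure and all claims are elementary. If $\bar h=0$, then (c) is trivial and (a) is proved in \cite{ALR87}. In this case (b) follows from (a), Markov's inequality and
\[
\E\big[Z_N^2\,\bar G^{\otimes2}(|R|>\eta)\big]\le(\E Z_N)^2(N+1)e^{-(1-\bar\beta^2)\eta^2N/2}.\qedhere
\]
\end{proof}

\subsection{Gaussian conditioning}

Apply Gram--Schmidt to $m^{[1]},\dots,m^{[t]},m^1,\dots,m^\ell$. Whenever a vector lies in the span of its predecessors, use instead the first coordinate vector outside that span. This gives orthonormal vectors $\phi_1,\dots,\phi_r$, with $r=t+\ell$, such that $\phi_j$ is a function of $J\phi_1,\dots,J\phi_{j-1}$. Let $\Phi$ be the matrix with these columns and $V$ its range. Put $Q=\Phi\Phi^{\mathsf T}$ and $P=I-Q$. Let $\mathcal F$ be the $\sigma$-field generated by $J\Phi$.

\begin{lemma}\label{lem:frame}
Given $\mathcal F$, the matrix $PJP$ has the law of $PJ'P$, with $J'$ an independent GOE matrix. Suppose $r=O(\log N)$, and fix $\omega>0$. On an enlarged probability space there is an $N\times r$ matrix $\Xi$ such that, with probability at least $1-e^{-cN}$, we have $\|J\|\le3$ and the following.
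\begin{itemize}
\item[(F1)] $\|J-PJP-(\Xi\Phi^{\mathsf T}+\Phi\Xi^{\mathsf T})/\sqrt N\|\le\omega$.
\item[(F2)] For all orthonormal $u,u'\in\R^r$, the empirical law of the pairs $((\Xi u)_i,(\Xi u')_i)$ is within quadratic Wasserstein distance $\omega$ of the standard Gaussian law on $\R^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $P_j$ project onto the orthogonal complement of $\phi_1,\dots,\phi_j$. By rotation invariance and induction, given the first $j-1$ products, the objects $\phi_j\cdot J\phi_j$, $P_jJ\phi_j$ and $P_jJP_j$ are independent. Their laws are $N(0,2/N)$, $N(0,P_j/N)$ and that of $P_jJ'P_j$. This proves the first claim.

Take independent standard Gaussian vectors $g_j$. The columns $\Xi_j=\sqrt NP_jJ\phi_j+(I-P_j)g_j$ are then independent standard Gaussian vectors. Summing $P_{j-1}JP_{j-1}-P_jJP_j$ over $j$ shows that the matrix in (F1) equals
\[
\sum_j(\phi_j\cdot J\phi_j)\phi_j\phi_j^{\mathsf T}-N^{-1/2}\sum_{i\le j}(\phi_i\cdot g_j)(\phi_i\phi_j^{\mathsf T}+\phi_j\phi_i^{\mathsf T}).
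\]
Its squared Frobenius norm is at most $C/N$ times a chi-square variable with $O(r^2)$ degrees of freedom. This gives (F1).

For fixed $u,u'$, the distance in (F2) has mean $o(1)$ and is $N^{-1/2}$-Lipschitz in $\Xi$. Gaussian concentration and a net of $e^{O(r)}$ pairs prove (F2), since $\|\Xi\|\le2\sqrt N$ outside probability $e^{-cN}$. The bound on $\|J\|$ is standard.
\end{proof}

\subsection{Finding the center}

Define
\[
K(m)=\beta(J-PJP)-\beta^2\chi_mQ+2\beta^2mm^{\mathsf T}/N .
\]
Direct differentiation gives $\nabla F(m)=\beta Jm+h\one-\operatorname{artanh}m-\beta^2\chi_mm$ and
\begin{equation}\label{eq:hess}
x\cdot\nabla^2F(m)x=x\cdot(K(m)-D(m)^{-1})x\qquad(x\in V).
\end{equation}

\begin{proposition}\label{prop:center}
There are $c_0,\rho_0,\tau,C_1>0$, depending only on the reference point, with the following property. Let $\ell=\lceil C_1\log N\rceil$ and $\rho\in(0,\rho_0)$. Take $t$ large and then $\varrho$ small. With probability at least $1-e^{-cN}$, the point $m=m^\ell$ satisfies:
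\begin{itemize}
\item[(i)] $|\nabla F(m)|\le1$, $|m-m^{[t]}|\le\rho\sqrt N$, $|\chi_m-\chi|\le\rho$ and $|F(m)/N-\varphi|\le\rho$;
\item[(ii)] $\beta^2N^{-1}\sum_i(1-m_i^2)^2\le(1+\alpha)/2$;
\item[(iii)] $\|K(m)\|\le C_1$, and $K(m)\preceq D(m')^{-1}-c_0I$ for all $m'\in(-1,1)^N$ with $|m'-m|\le\rho_0\sqrt N$.
\end{itemize}
These properties are $\mathcal F$-measurable.
\end{proposition}
\begin{proof}
We work on the event of Lemma~\ref{lem:frame}, choosing $\omega$ small after $t$. In Steps 1 and 2 we take $(\beta,h)=(\bar\beta,\bar h)$. Passing to the actual parameters changes $F/N$, $\nabla F/\sqrt N$ and $K$ by $O(\varrho)$.

\emph{Step 1: Bolthausen's iteration.} Suppose $q>0$. Write $\approx$ for equality up to an error that vanishes as $\omega\to0$ with $t$ fixed. Errors in $\R^N$ are measured after division by $\sqrt N$. Put $u^k=\Phi^{\mathsf T}m^{[k]}/\sqrt N$. We claim that, for $1\le k\le t$,
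\begin{equation}\label{eq:se}
|u^k|^2\approx q,\qquad \Xi^{\mathsf T}m^{[k]}/N\approx\beta\chi u^{k-1},\qquad y^{[k+1]}\approx h\one+\beta\Xi u^k .
\end{equation}
By (F1), $Jm^{[k]}\approx\Xi u^k+\Phi\Xi^{\mathsf T}m^{[k]}/\sqrt N$, so the second relation implies the third. For $k=1$ the first relation is exact, and the second follows from (F2).

For $k\ge2$, induction gives $m^{[k]}\approx\tanh(h\one+\beta\Xi u^{k-1})$. The first relation follows from (F2) and the equation for $q$. If $\mathsf z$ is a standard Gaussian in $\R^r$, then, uniformly over unit vectors $u$,
\[
u\cdot\Xi^{\mathsf T}m^{[k]}/N\approx\E\big[(u\cdot\mathsf z)\tanh(h+\beta u^{k-1}\cdot\mathsf z)\big]\approx\beta\chi\,u\cdot u^{k-1},
\]
by Gaussian integration by parts. This proves \eqref{eq:se}.

Let $\psi(s)=\E\tanh(h+\beta Z)\tanh(h+\beta Z')$, where $Z,Z'$ are centered Gaussians with variance $q$ and covariance $s$. Then $\psi(q)=q$. Integration by parts and Cauchy--Schwarz give $0\le\psi'\le\alpha$. By (F2), $|u^{k+1}-u^k|^2$ is thus at most $\alpha|u^k-u^{k-1}|^2$ plus a vanishing error, for $2\le k<t$. Hence $|u^t-u^{t-1}|^2\le4\alpha^{t-2}$ up to a vanishing error.

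Put $\gamma=u^t/|u^t|$, and note the identities
\begin{align*}
\nabla F(m^{[t]})&=y^{[t+1]}-y^{[t]}+\beta^2(\chi m^{[t-1]}-\chi_{m^{[t]}}m^{[t]}),\\
-\Psi(m^{[t]})&=\textstyle\sum_i\log2\cosh y_i^{[t]}-m^{[t]}\cdot y^{[t]}.
\end{align*}
By \eqref{eq:se}, the quantities $m^{[t]}\cdot(y^{[t]}-h\one)/N$ and $\beta m^{[t]}\cdot Jm^{[t]}/(2N)$ are both close to $\beta^2\chi q$, so they cancel in $F$. We conclude that
\begin{equation}\label{eq:start}
\begin{gathered}
|m^{[t]}-\sqrt{qN}\,\Phi\gamma|+|m^{[t]}-\tanh(h\one+\beta\sqrt q\,\Xi\gamma)|+|\nabla F(m^{[t]})|\le\epsilon\sqrt N,\\
|F(m^{[t]})/N-\varphi|\le\epsilon,
\end{gathered}
\end{equation}
where $\epsilon$ is as small as we wish if $t$ is large and $\omega$ is small. If $q=0$, then $m^{[t]}=0$ and \eqref{eq:start} holds with $\gamma=0$.

\emph{Step 2: stability.} Let $\mathcal B=\{m\in(-1,1)^N:|m-m^{[t]}|\le2\rho_0\sqrt N\}$, and assume $\epsilon,\omega,\varrho\le\rho_0$. We show that
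\begin{equation}\label{eq:stable}
K(m)\preceq D(m')^{-1}-c_0I\qquad(m,m'\in\mathcal B).
\end{equation}
For $x\in\R^N$, write $\Phi^{\mathsf T}x=\sa_0\gamma+\sa$ and $\Xi^{\mathsf T}x/\sqrt N=\sbb_0\gamma+\sbb$, with $\sa,\sbb\perp\gamma$. When $q=0$, omit $\sa_0$, $\sbb_0$ and the $2\times2$ blocks below. By (F1) and \eqref{eq:start},
\[
x\cdot K(m)x=\beta^2(2q-\chi)\sa_0^2+2\beta\sa_0\sbb_0+2\beta\,\sa\cdot\sbb-\beta^2\chi|\sa|^2+O(\rho_0)|x|^2 .
\]
For $s>0$ we have $2\beta\,\sa\cdot\sbb-\beta^2\chi|\sa|^2\le\beta^2s|x|^2+|\sbb|^2/(\chi+s)$. With $Lx=(\sa_0,\sbb_0,\sbb)$, this gives
\[
K(m)\preceq L^{\mathsf T}ML+(\beta^2s+C\rho_0)I,\qquad M=M_0\oplus\frac{I}{\chi+s},\qquad M_0=\begin{pmatrix}\beta^2(2q-\chi)&\beta\\ \beta&0\end{pmatrix}.
\]
Put $s'=\beta^2s+s^2$ and $\mathsf G=L(D(m')^{-1}-s'I)^{-1}L^{\mathsf T}$. It suffices to show that the top eigenvalue of $\mathsf G^{1/2}M\mathsf G^{1/2}$ is at most one. Indeed, this gives $L^{\mathsf T}ML\preceq D(m')^{-1}-s'I$, and hence \eqref{eq:stable} with $c_0=s^2/2$ when $\rho_0$ is small.

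Let $\mu=\tanh(h+\beta\sqrt q\,z)$, $v=1-\mu^2$ and $v_s=v/(1-s'v)$. Apply (F2) to $\gamma$ and an arbitrary unit vector orthogonal to it, and use \eqref{eq:start}. The diagonal weights in $\mathsf G$ are bounded Lipschitz functions of $m_i'$, so Cauchy--Schwarz gives
\[
\big\|\mathsf G-\mathsf G_s\oplus(\E v_s)I\big\|\le C\rho_0,\qquad
\mathsf G_s=\E\left[v_s\begin{pmatrix}\mu^2/q&\mu z/\sqrt q\\ \mu z/\sqrt q&z^2\end{pmatrix}\right].
\]
In the second block, $\E v_s=\chi+\alpha s+O(s^2)<\chi+s$ for small $s$.

For the first block, put $s_1=\E v(1-3\mu^2)$ and $s_2=\E v\mu^2$. Then $\beta^2(s_1+2s_2)=\alpha$. Integration by parts and a direct calculation give
\[
\mathsf G_0=\begin{pmatrix}s_2/q&\beta s_1\\ \beta s_1&\chi-2\beta^2qs_1\end{pmatrix},\qquad
\det(I-M_0\mathsf G_0)=(1-\beta^2s_1)(1-\alpha)>0 .
\]
Since $\det M_0\le0$, one eigenvalue of $\mathsf G_0^{1/2}M_0\mathsf G_0^{1/2}$ is nonpositive. The other is therefore less than one. Choosing $s$ small and then $\rho_0$ small proves \eqref{eq:stable}.

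\emph{Step 3: the ascent.} We return to the actual parameters. Let $C_2$ bound $\|\nabla^2(F+\Psi)\|$ on the cube, and take $\tau=1/(1+C_2)$. Write
\[
\KL(u\|m)=\Psi(u)-\Psi(m)-\nabla\Psi(m)\cdot(u-m)\ge|u-m|^2/2 .
\]
Since $\nabla^2\Psi=D^{-1}\succeq I$, we have $-\nabla^2F\preceq\tau^{-1}\nabla^2\Psi$ everywhere. At points of $\mathcal B$ and in directions of $V$, \eqref{eq:hess} and \eqref{eq:stable} give $-\nabla^2F\succeq c_0I$. Combining this with $-\nabla^2F\succeq\nabla^2\Psi-C_2I$ gives $-\nabla^2F\succeq\lambda\nabla^2\Psi$ there, where $\lambda=c_0/(c_0+C_2)$. Consequently
\begin{equation}\label{eq:rel}
-\tau^{-1}\KL(u\|m)\le F(u)-F(m)-\nabla F(m)\cdot(u-m)\le-\lambda\KL(u\|m).
\end{equation}
The left inequality always holds, and the right one holds for $u,m\in V\cap\mathcal B$. All iterates lie in $V$. With $\res^k=\nabla F(m^k)$, the update \eqref{eq:ascent} gives
\begin{gather}
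\tau\res^k\cdot(u-m^{k+1})=\KL(u\|m^k)-\KL(u\|m^{k+1})-\KL(m^{k+1}\|m^k),\label{eq:three}\\
|\res^{k+1}|\le(1-\tau)|\res^k|+C_2|m^{k+1}-m^k|.\label{eq:res}
\end{gather}
Taking $u=m^k$ in \eqref{eq:three} and using \eqref{eq:rel} shows that $F(m^k)$ is nondecreasing.

Suppose $m^0,\dots,m^k\in\mathcal B$. Monotonicity and \eqref{eq:rel} give $\lambda\KL(m^i\|m^0)\le|\res^0||m^i-m^0|$ for $i\le k$. Hence
\begin{equation}\label{eq:stay}
|m^i-m^0|^2+\KL(m^i\|m^0)+|F(m^i)-F(m^0)|\le C|\res^0|^2 .
\end{equation}
By \eqref{eq:res}, $|m^{k+1}-m^k|\le\tau|\res^k|\le C|\res^0|$. Since $|\res^0|\le C(\epsilon+\varrho)\sqrt N$, induction shows that all iterates stay in $\mathcal B$ and satisfy \eqref{eq:stay}.

For $u=m^\ell$ and $k<\ell$, \eqref{eq:rel} and \eqref{eq:three} now give
\[
0\le\tau\big(F(m^\ell)-F(m^{k+1})\big)\le(1-\tau\lambda)\KL(m^\ell\|m^k)-\KL(m^\ell\|m^{k+1}).
\]
Thus $|m^\ell-m^k|\le C(1-\tau\lambda)^{k/2}|\res^0|$. By \eqref{eq:res}, $|\res^\ell|\le C\ell(1-\tau\lambda)^{\ell/2}\sqrt N$, which is at most one when $C_1$ is large. The remaining claims follow from \eqref{eq:start}, \eqref{eq:stable}, \eqref{eq:stay} and (F2).
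\end{proof}

\section{The SK model}\label{sec:sk}

Condition on $\mathcal F$, and assume the conclusions of Proposition~\ref{prop:center}. Write $K=K(m)$ and $\res=\nabla F(m)$. Let $\Pi$ project onto $W=V+JV+\R\res$, whose dimension is at most $2r+1=O(\log N)$. Let $\nu$ be the law of $x=\sigma-m$, where the spins are independent with means $m_i$. Then $|x|\le2\sqrt N$ and $\E_\nu e^{u\cdot x}\le e^{|u|^2/2}$. Gaussian linearization gives
\begin{equation}\label{eq:subg}
\E_\nu e^{|\Pi x|^2/4}\le2^{\dim W/2}\le N^C .
\end{equation}

We apply Section~\ref{sec:hermite} to the process
\[
X(x)=\tfrac\beta2\,Px\cdot JPx,\qquad\Gamma(x,x')=\frac{\beta^2}{2N}(Px\cdot Px')^2 .
\]
These formulas, and hence $w_j$, make sense on all of $\R^N$. Define
\begin{equation}\label{eq:U}
U(x)=\tfrac12x\cdot Kx+\res\cdot x+\frac{\beta^2}{4N}\big(4(m\cdot x)|Qx|^2+|Qx|^4\big).
\end{equation}
This is a polynomial in $\Pi x$, and $|U|\le C(1+|\Pi x|^2)$ on the support of $\nu$.

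Since $1/\nu(x)=\exp(-\Psi(m)-x\cdot\operatorname{artanh}m)$, we have
\[
Z_N=e^{F(m)}\,\E_\nu\exp\big\{\tfrac\beta2x\cdot Jx+\res\cdot x+\beta^2\chi_m\,m\cdot x-\tfrac14N\beta^2\chi_m^2\big\}.
\]
On the support of $\nu$, $|Px|^2=N\chi_m-2m\cdot x-|Qx|^2$. Substituting this into $\Gamma(x,x)$ shows that the exponent equals $U(x)+X(x)-\Gamma(x,x)/2$. Thus
\begin{equation}\label{eq:identity}
Z_N=e^{F(m)}\,Y(e^U).
\end{equation}

\subsection{A local second moment bound}

Write $U_+=\max(U,0)$.

\begin{lemma}\label{lem:local}
There are $\eps_0,\eta\in(0,1)$, depending only on the reference point, such that the event $\mathcal L=\{|\Pi x|,|\Pi x'|\le\eta\sqrt N,\ |x\cdot x'|\le2\eta N\}$ satisfies
\[
\E_\nu\Big[\one_{\mathcal L}\exp\big\{(1+\eps_0)(U_++U_+'+\Gamma)+\eps_0(|\Pi x|^2+|\Pi x'|^2)\big\}\Big]\le N^C .
\]
\end{lemma}
\begin{proof}
Put $\zeta=(\Pi x,\Pi x',x\cdot x'/\sqrt N)$, a vector in a space of dimension $r'=O(\log N)$. Define
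\[
f(\zeta)=\tfrac12(\zeta_1\cdot K\zeta_1)_++\tfrac12(\zeta_2\cdot K\zeta_2)_++\tfrac12\beta^2\zeta_3^2 .
\]
On $\mathcal L$, the exponent in the lemma is at most $f(\zeta)+C(\eps_0+\eta)|\zeta|^2+C/\eps_0$.

We first find $c_3,\rho_1>0$ with the following property. If a law $\mu$ of $(x,x')$ has relative entropy $\mathcal H\le\rho_1N$ with respect to $\nu^{\otimes2}$, then the mean $\bar\zeta$ of $\zeta$ under $\mu$ satisfies
\begin{equation}\label{eq:entropy}
\mathcal H\ge f(\bar\zeta)+c_3|\bar\zeta|^2 .
\end{equation}
Let $\bar x,\bar x'$ be the means of $x,x'$ under $\mu$. Let $I_i$ be the mutual information of $x_i$ and $x_i'$. Superadditivity of relative entropy gives
\[
\mathcal H\ge\KL(m+\bar x\|m)+\KL(m+\bar x'\|m)+\sum_iI_i .
\]
In particular, $|\bar x|^2,|\bar x'|^2\le2\rho_1N$. For small $\rho_1$, Proposition~\ref{prop:center}(iii) and $D^{-1}\succeq I$ yield
\[
\KL(m+\bar x\|m)=\int_0^1(1-s)\,\bar x\cdot D(m+s\bar x)^{-1}\bar x\,ds\ge\tfrac12(\bar x\cdot K\bar x)_++c|\bar x|^2 .
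\]
The same bound holds for $\bar x'$.

Let $s$ be the average over $i$ of $\operatorname{Cov}_\mu(x_i,x_i')$. Pinsker's inequality gives $s^2\le2\rho_1$. Put $\bar v=N^{-1}\sum_i\operatorname{Var}_\mu(x_i)\operatorname{Var}_\mu(x_i')$. Test each $I_i$ against the function $\vartheta(x_i-\bar x_i)(x_i'-\bar x_i')$, which is bounded by $4|\vartheta|$. The variational formula for entropy gives
\[
\sum_iI_i\ge N\vartheta s-\tfrac12N\vartheta^2\bar v\,e^{4|\vartheta|}.
\]
Take $\vartheta=\lambda s$ with $\lambda=\beta^2+(1-\alpha)/4$. By Proposition~\ref{prop:center}(ii), $\lambda\bar ve^{4|\vartheta|}\le1$ for small $\rho_1$. Hence $\sum_iI_i\ge\lambda Ns^2/2$. Finally, $\bar\zeta_3=\sqrt Ns+\bar x\cdot\bar x'/\sqrt N$, so
\[
Ns^2\ge\bar\zeta_3^2-\sqrt{2\rho_1}\,(\bar\zeta_3^2+|\bar x|^2).
\]
Adding the three estimates proves \eqref{eq:entropy}.

Now partition the space of $\zeta$ into unit cubes. For a cube meeting $\zeta(\mathcal L)$, let $\mu$ be $\nu^{\otimes2}$ conditioned on that cube. The cube has probability $e^{-\mathcal H}$ and contains $\bar\zeta$. If $\eps_0$ and $\eta$ are small, the exponent on its intersection with $\mathcal L$ is at most $f(\bar\zeta)+\frac12c_3|\bar\zeta|^2+Cr'$.

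When $\mathcal H\le\rho_1N$, \eqref{eq:entropy} bounds the contribution of the cube by $\exp(-\frac12c_3|\bar\zeta|^2+Cr')$. When $\mathcal H>\rho_1N$, the same bound holds for small $\eta$, because $|\bar\zeta|^2\le C\eta^2N+Cr'$. The sum over all cubes is at most $e^{Cr'}\le N^C$.
\end{proof}

For each $x$ with $|\Pi x|\le\eta\sqrt N$, Chebyshev's inequality gives $(x,x')\in\mathcal L$ with probability at least $1/2$. Therefore
\begin{equation}\label{eq:single}
\E_\nu\Big[\one\{|\Pi x|\le\eta\sqrt N\}\,e^{(1+\eps_0)U_++\eps_0|\Pi x|^2}\Big]\le N^C .
\end{equation}

\subsection{Removing distant pairs}

For a constant $\eta_1\le\eta/4$, set
\[
\cS=\{|\Pi x|\le\eta_1\sqrt N\},\qquad g=\one_\cS e^U,\qquad\cN=\{|R-q|\le\eta\}.
\]

\begin{proposition}\label{prop:skH}
The constants $\eta_1,\rho,t,\varrho$ can be chosen so that the following holds. There is an event in $\mathcal F$, of probability at least $1-e^{-cN}$, on which Proposition~\ref{prop:center} applies and {\rm(H1)--(H3)} hold for the conditional law. Moreover, with probability at least $1-e^{-cN}$, the event $\cE$ occurs and
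\begin{equation}\label{eq:restrict}
0\le\log Y(e^U)-\log Y(g)\le e^{-cN}.
\end{equation}
\end{proposition}
\begin{proof}
Let $2c_1$ be the rate in Proposition~\ref{prop:inputs}(b) for $\eta$. We choose the remaining constants in the order $c_*,\eta_1,c_2,\rho,t,\varrho$.

\emph{Step 1: the Gibbs measure.} Put $\eta'=\eta_1^2/128$, and let $6c_2$ be the rate in Proposition~\ref{prop:inputs}(b) for $\eta'$. For large $t$, with probability at least $1/2$, the disorder satisfies both overlap bounds, together with
\[
\|J\|\le3,\qquad|\bar\sigma-m^{[t]}|\le\rho\sqrt N,\qquad|N^{-1}\log Z_N(\bar\beta,\bar h)-\varphi|\le\rho .
\]
Call this set of matrices $\mathcal G$.

For a matrix in $\mathcal G$, consider two sets of configurations, each of $\bar G$-mass at least $e^{-2c_2N}$. Their barycenters have inner product within $2\eta'N$ of $qN$. Applying this to one such set and the whole cube shows that its barycenter is within $\sqrt{8\eta'N}=\eta_1\sqrt N/4$ of $\bar\sigma$. Hence, for every unit vector $u$,
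\begin{equation}\label{eq:half}
\bar G\big(u\cdot(\sigma-\bar\sigma)>\eta_1\sqrt N/4\big)\le e^{-2c_2N}.
\end{equation}

By Gaussian isoperimetry, with probability at least $1-e^{-\varrho^2N/4}$ there is $\tilde J\in\mathcal G$ with $\|J-\tilde J\|\le\varrho$. The Boltzmann weights for $(\beta,h,J)$ and $(\bar\beta,\bar h,\tilde J)$ differ by factors of at most $e^{C\varrho N}$. The two values of $m^{[t]}$ differ by at most $C_t\varrho\sqrt N$. For small $\rho$ and $\varrho$, Proposition~\ref{prop:center}(i) thus gives $|m-\bar\sigma(\tilde J)|\le\eta_1\sqrt N/4$.

Apply \eqref{eq:half} to a $\frac12$-net of the unit sphere of $W$, which has $N^{O(1)}$ points. Let $G$ be the actual Gibbs measure, and recall \eqref{eq:identity}. We find that the event
\[
\cE_0=\big\{G(\cS^c)\le e^{-c_2N},\quad G^{\otimes2}(\cN^c)\le e^{-c_1N},\quad|\log Y(e^U)|\le3\rho N\big\}
\]
has probability at least $1-e^{-cN}$. On $\cE_0$ we have \eqref{eq:restrict} and, for small $\rho$,
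\begin{equation}\label{eq:null}
\Far\le e^{-3c_1N/4},\qquad Y(1)\ge Y(g)/\max g\ge e^{-C(\eta_1^2+\rho)N}.
\end{equation}
The required event in $\mathcal F$ is that Proposition~\ref{prop:center} applies and $\pr(\cE_0\mid\mathcal F)\ge1/2$.

\emph{Step 2: the conditions.} If $\Far$ vanishes identically, (H3) is trivial. Otherwise, consider $\log\Far$ under the planted law. It is $C\sqrt N$-Lipschitz in $\sg$. It is also convex and $C\sqrt N$-Lipschitz in $x^*$ on the convex hull of the support of $\nu$, since each $\Gamma(x,x^*)$ has these properties. The two concentration inequalities verify the hypothesis of Lemma~\ref{lem:transfer}, with $c_f$ depending only on $\bar\beta$.

Apply that lemma with $s=c_1/4$, using \eqref{eq:null}. For all small $\eta_1$ and $\rho$, it gives
\[
\pr^*(\Far>e^{-c_1N/2})\le Ce^{-c_fc_1^2N/64}.
\]
Thus (H3) holds, and $\cE_0\subseteq\cE$, with $c_*=\min\{c_1/2,\,c_fc_1^2/128,\,\eta^2/16\}$. This constant does not depend on $\eta_1$ or $\rho$.

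We have $\max g\le e^{C+C\eta_1^2N}$. Also $|\Pi x|^2\le2\dim W$ with $\nu$-probability at least $1/2$, so $\E_\nu g\ge N^{-C}$. This proves (H1) for small $\eta_1$.

Finally, $x\cdot x'=NR-|m|^2-m\cdot x-m\cdot x'$. Hence $\cN\cap(\cS\times\cS)\subseteq\mathcal L$ if $\rho\le\eta/2$. Lemma~\ref{lem:local} gives the first part of (H2), and Hoeffding's inequality gives the second.
\end{proof}

\subsection{Polynomial approximation of the weight}

The Taylor series of $e^U$ need not converge after averaging, because $K$ may have large negative eigenvalues. We use Euler summation instead. For a small constant $\vartheta>0$, let $B_n$ be binomial with parameters $n$ and $\vartheta$, and put
\begin{equation}\label{eq:euler}
\mathsf p_n(s)=\sum_{k=0}^n\pr(B_n\ge k)\frac{s^k}{k!}.
\end{equation}

\begin{lemma}\label{lem:poly}
For $1\le n\le cN$ and $j\ge0$,
\[
\|Y_j(\mathsf p_n(U))-Y_j(g)\|_2\le C^{j+1}(N^Ce^{-cn}+e^{-cN}),\qquad\|\mathsf p_n(U)\|_{L^2(\nu)}\le N^CC^n .
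\]
\end{lemma}
\begin{proof}
Fix a small $\eps_1>0$. Integrating over the circle with diameter $[-\eps_1,1+\eps_1]$, the residue theorem gives
\[
e^s-\mathsf p_n(s)=\frac1{2\pi i}\oint e^{\lambda s}\Big(1-\vartheta+\frac\vartheta\lambda\Big)^n\frac{d\lambda}{\lambda(\lambda-1)} .
\]
On this circle $\operatorname{Re}(1/\lambda)<1$, so $|1-\vartheta+\vartheta/\lambda|\le e^{-c}$ for small $\vartheta$. Therefore $|e^s-\mathsf p_n(s)|\le Ce^{-cn}e^{s_++\eps_1|s|}$. By \eqref{eq:single}, the $L^{1+\eps_0}(\nu)$ norm of $\one_\cS(\mathsf p_n(U)-e^U)$ is at most $N^Ce^{-cn}$.

Outside $\cS$ we use $|\mathsf p_n(U)|\le(CN/n)^n$ and $\nu(\cS^c)\le e^{-cN}$, which follows from \eqref{eq:subg}. For $n\le cN$ this part has norm at most $e^{-cN}$.

For any function $f$, \eqref{eq:orth} and H\"older's inequality give
\[
\|Y_j(f)\|_2^2\le\|f\|_{L^{1+\eps_0}(\nu)}^2\,\|\Gamma^j/j!\|_{L^{1+1/\eps_0}(\nu^{\otimes2})}.
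\]
The last norm is at most $C^{j+1}$. Indeed, $\Gamma^j/j!\le M^je^{\Gamma/M}$ for every $M>0$, and, given $x'$, the variable $x\cdot Px'/\sqrt N$ is subgaussian with a constant parameter. This proves the first bound. The second follows from $|\mathsf p_n(U)|\le M^ne^{|U|/M}$ and \eqref{eq:subg}, with $M$ a large constant.
\end{proof}

\subsection{Summation over small sets of sites}

Let $y_i\sim N(0,1-m_i^2)$ be independent of one another and of $x$. For $B\subseteq[N]$, let $x^B$ agree with $x$ on $B$ and with $y$ elsewhere. Define
\begin{equation}\label{eq:hybrid}
Y_j(f;B)=\E_{x,y}[f(x)w_j(x^B)],\qquad Y_{j,b}(f)=\sum_{|A|\le b}\ \sum_{B\subseteq A}(-1)^{|A\setminus B|}Y_j(f;B).
\end{equation}
The weight $f$ always sees the true spins. By M\"obius inversion, $Y_{j,N}(f)=Y_j(f)$.

\begin{lemma}\label{lem:replace}
For $j\le d\le N$ and every function $f$,
\[
\|Y_j(f)-Y_{j,b}(f)\|_2\le C^d(d/N)^{b/4}\|f\|_{L^2(\nu)} .
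\]
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. For a multi-index $k=(k_i)$ with $\sum k_i=2j$, let $M(k)$ be the error obtained when $w_j$ is replaced by the monomial with exponents $k$. Then
\[
M(k)=\sum_{|A|>b}\E_\nu\Big[f\prod_{i\in A}(x_i^{k_i}-\E y_i^{k_i})\Big]\prod_{i\notin A}\E y_i^{k_i}.
\]
By \eqref{eq:orth}, the squared error is $(\beta^2/2N)^j/j!$ times the squared norm of the tensor with entries $M(k)$, projected by $P^{\otimes2j}$. Dropping the projection gives
\begin{equation}\label{eq:tensor}
\|Y_j(f)-Y_{j,b}(f)\|_2^2\le\frac{(\beta^2/2N)^j(2j)!}{j!}\sum_k\frac{M(k)^2}{\prod_ik_i!}.
\end{equation}

Put $\hat x_i=x_i/\sqrt{1-m_i^2}$ and $\hat f(B)=\E_\nu[f\prod_{i\in B}\hat x_i]$, so that $\sum_B\hat f(B)^2=\|f\|_{L^2(\nu)}^2$. Since $x_i$ takes two values, we can write $x_i^{k_i}-\E y_i^{k_i}=c_i+c_i'\hat x_i$. Here $c_i=0$ if $k_i\le2$. The numbers $c_i$, $c_i'$ and $\E y_i^{k_i}$ are bounded in absolute value by $C^{k_i}\sqrt{k_i!}$.

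Thus $M(k)$ is a sum of at most $3^{2j}$ terms, indexed by $B\subseteq A\subseteq\operatorname{supp}k$ with $|A|>b$. Each is at most $C^j|\hat f(B)|\prod_i\sqrt{k_i!}$ in absolute value. A nonzero term has $k_i\ge1$ on $B$, $k_i\ge3$ on $A\setminus B$, and $k_i\ge2$ on the rest of the support. Hence
\[
2j\ge2|\operatorname{supp}k\setminus B|+|A|,\qquad\text{so}\qquad|\operatorname{supp}k\setminus B|\le j-b/2 .
\]
For fixed $B$, the number of such $k$ is at most
\[
4^j\sum_{s\le j-b/2}\binom Ns\le(4e)^j(N/j)^{j-b/2}.
\]
By Cauchy--Schwarz, the sum in \eqref{eq:tensor} is at most $C^j(N/j)^{j-b/2}\|f\|_{L^2(\nu)}^2$. The prefactor is at most $(Cj/N)^j$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:cost}
For $j\le d\le N$, the number $Y_{j,b}(\mathsf p_n(U))$ can be computed exactly, on every input, in at most $N^CC^{n+d}(N/d)^b$ operations.
\end{lemma}
\begin{proof}
The number of triples consisting of $A$, a subset $B\subseteq A$, and a value of $(x_i)_{i\in B}$ is $\sum_{s\le b}\binom Ns3^s\le(N/d)^be^{3d}$. Given the spins on $B$, the factors $\mathsf p_n(U(x))$ and $w_j(x^B)$ are independent. We compute their conditional means separately.

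The first factor is a polynomial of degree at most $4n$ in the $\dim W$ coordinates of $\Pi x$. It has at most $2^{4n+\dim W}\le N^C16^n$ monomials. The moment generating function of $\Pi x$ is a product of $N$ explicit single-site factors. Multiplying their power series, truncated at degree $4n$, gives all the required moments.

The second factor is an explicit polynomial of degree at most $j$ in the two quadratic forms $X(x^B)$ and $|Px^B|^2$. Conditionally, $x^B$ is Gaussian, with some mean $u$ and covariance $\Sigma$. If $M$ is a formal linear combination of the matrices of these two forms, then
\[
\log\E\exp(x^B\cdot Mx^B)=\sum_{k\ge1}2^{k-1}\Big(\frac{\tr(\Sigma M)^k}k+u\cdot M(\Sigma M)^{k-1}u\Big).
\]
Exponentiating this series in two variables up to degree $j$ gives the joint moments in $N^C$ operations.
\end{proof}

\section{Mixed $p$-spin models}\label{sec:mixed}

In a weak field no centering is needed. Let $\nu$ be the law of independent spins with mean $\hat h=\tanh h$. Apply Section~\ref{sec:hermite} with $X=\beta H_N$, $g=1$ and $\cN=\{|R|\le\eta\}$. The variance $\Gamma(\sigma,\sigma)$ is an explicit constant, and
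\begin{equation}\label{eq:mixedid}
Z_N=(2\cosh h)^Ne^{\Gamma(\sigma,\sigma)/2}\,Y(1).
\end{equation}

\subsection{Removing distant pairs}

\begin{proposition}\label{prop:mixedH}
For small $\eta$, conditions {\rm(H1)--(H3)} hold and $\pr(\cE^c)\le e^{-cN}$, uniformly in the range of Theorem~\ref{thm:mixed}.
\end{proposition}
\begin{proof}
Condition (H1) is trivial. On $\cN$ we have $|\Gamma|\le(\beta_0^2\xi''(0)/2+C\eta)NR^2+C$. Under $\nu^{\otimes2}$, the variable $\sqrt N(R-\hat h^2)$ is subgaussian with variance parameter one, and $N\hat h^4\le h_0^4$. Since $\beta_0^2\xi''(0)<1$, condition (H2) follows.

The density of $\nu$ with respect to the uniform law is $e^{O(N^{3/4})}$. For the remaining claims we may therefore take $h=0$, at the price of decreasing the rates. Write $Y_\beta$ for $Y(1)$ and $\pr^*_\beta$ for the planted law. Choose $\beta'>\beta_0$ with $\E\log Y_{\beta'}=o(N)$. For $\beta\le\beta'$, the variable $Y_\beta$ can be realized as a conditional expectation of $Y_{\beta'}$. Jensen's inequality and Gaussian concentration give $\log Y_\beta=o(N)$ in probability, uniformly in $\beta\le\beta'$.

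Flipping spins preserves the law of the disorder. Hence, under a planted law, the conditional distributions of $\log Y_\beta$ and $\log\Far$ do not depend on the planted configuration $\sigma^*$. Both functions thus satisfy the concentration hypothesis of Lemma~\ref{lem:transfer}. In particular, for each fixed $s>0$,
\[
\pr^*_{\beta'}(Y_\beta>e^{sN})\le e^{-cN}.
\]

Let $Y_\beta[R]$ be the part of $Y_\beta$ coming from configurations with overlap $R$ with $\sigma^*$. Couple $\pr_\beta^*$ and $\pr^*_{\beta'}$ by using the same $\sigma^*$ and the same noise. Outside $\pr^*_\beta$-probability $e^{-cN}$, both of the following hold for all $R$:
\begin{align*}
\log Y_\beta[R]&\le N\big(s-\beta(\beta'-\beta)\xi(R)\big)+C,\\
\log Y_\beta[R]&\le N\big(s+\beta^2\xi(R)-R^2/2\big)+C .
\end{align*}
The first comes from the coupling, and the second from Markov's inequality. Averaging them with weights $\beta/\beta'$ and $1-\beta/\beta'$ cancels $\xi(R)$. It leaves the bound $N(s-(1-\beta_0/\beta')R^2/2)+C$.

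Put $Y^{\rm far}(\sigma^*)=\sum_{|R|>\eta}Y_\beta[R]$. Taking $s$ small gives $\pr^*_\beta(Y^{\rm far}(\sigma^*)>e^{-cN})\le e^{-cN}$. Equivalently, $\Delta=\E_\nu[w\one\{Y^{\rm far}>e^{-cN}\}]$ satisfies $\E\Delta\le e^{-cN}$. Since
\[
\Far=\E_\nu[wY^{\rm far}]\le Y_\beta(e^{-cN}+\Delta),
\]
Markov's inequality gives $\pr(\Far>e^{-c_1N})\le e^{-c_1N}$ for some $c_1>0$. A second application of Lemma~\ref{lem:transfer} proves (H3).
\end{proof}

\subsection{Summation over small sets of sites}

Let the pair interactions act on a vector $y$ and the higher interactions on a vector $y'$. This defines $X$, $\Gamma$ and $w_j$ as functions of $(y,y')$. For $B\subseteq[N]$, take $y_i=y_i'=\sigma_i$ on $B$. Outside $B$, take independent $y_i\sim N(\hat h,1-\hat h^2)$ and $y_i'=0$. Let $Y_j(1;B)$ be the resulting mean of $w_j$, and define $Y_{j,b}(1)$ as in \eqref{eq:hybrid}.

Given the spins on $B$, the function $w_j$ is a polynomial in $y\cdot Jy$ and $|y|^2$. The proof of Lemma~\ref{lem:cost} therefore computes $Y_{j,b}(1)$ in $N^CC^d(N/d)^b$ operations.

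\begin{lemma}\label{lem:mixedreplace}
For $j\le d\le N$, we have $\|Y_j(1)-Y_{j,b}(1)\|_2\le C^d(d/N)^{b/12}$.
\end{lemma}
\begin{proof}
Split $\Gamma=\sum_p\Gamma_p$ by interaction order. Each $\Gamma_p$ is $O(N^{1-p})$ times an inner product of projected $p$th tensor powers. Expand $\Gamma^j/j!$ into the terms $\prod_p\Gamma_p^{j_p}/j_p!$ with $\sum_pj_p=j$. Fix one term, and put $n'=\sum_{p\ge3}pj_p$ and $n=2j_2+n'=O(d)$.

Let $M(k,k')$ be the error for the monomial $\prod_iy_i^{k_i}(y_i')^{k_i'}$, where $\sum k_i=2j_2$ and $\sum k_i'=n'$. As in \eqref{eq:tensor}, the contribution of our term to the squared error is at most
\[
(2j_2)!\,n'!\prod_p\frac{(CN^{1-p})^{j_p}}{j_p!}\sum_{k,k'}\frac{M(k,k')^2}{\prod_ik_i!\,k_i'!}.
\]
Since $1/s!\le e^dd^{-s}$ for every $s$, the prefactor is at most $C^d(d/N)^{n-j}$.

Let $s_1,s_2,s_3$ count the sites at which $k_i+k_i'$ is one, two, and at least three. The true and substituted moments at a site agree if $k_i'=0$ and $k_i\le2$. Thus $M(k,k')=0$ unless $n'+s_3>b$. Each site counted by $s_1$ contributes a factor $O(|\hat h|)$, so every summand is at most $C^d\hat h^{2s_1}$.

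There are at most $C^d(N/d)^{s_1+s_2+s_3}$ indices with given $s_1,s_2,s_3$. Since $\hat h^2\le h_0^2N^{-1/2}$ and $n\ge s_1+2s_2+3s_3$, their total is at most
\[
C^d(N/d)^{s_1/2+s_2+s_3}\le C^d(N/d)^{(n-s_3)/2}.
\]
The resulting exponent of $d/N$ is $n/2-j+s_3/2\ge n'/6+s_3/2\ge b/6$. Summing over the polynomially many choices of $(j_p)$ and $(s_1,s_2,s_3)$ completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Choosing the cutoffs}

Recall that $\Lambda=\log(N/\eps\delta)\ge\log N$. For constants $A_1,A_2,A_3$, set
\begin{equation}\label{eq:cutoffs}
d=\lceil A_1\Lambda\rceil,\qquad n=\lceil A_2d\rceil,\qquad b=\Big\lceil\frac{A_3d}{\log(N/d)}\Big\rceil .
\end{equation}
Let $T=\sum_{j\le d}Y_{j,b}(\mathsf p_n(U))$ for SK, and $T=\sum_{j\le d}Y_{j,b}(1)$ for mixed models. In the SK case, the next proposition is conditional on $\mathcal F$, on the event of Proposition~\ref{prop:skH}.

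\begin{proposition}\label{prop:ms}
For each $A>0$ there are $A_1,A_2,A_3,\kappa>0$ such that $\|T-Y(g)\one_\cE\|_2\le e^{-A\Lambda}$ whenever $\Lambda<\kappa N$. Computing $T$ takes $e^{O(\Lambda)}$ operations.
\end{proposition}
\begin{proof}
Proposition~\ref{prop:degree} and Lemmas~\ref{lem:poly}, \ref{lem:replace} and~\ref{lem:mixedreplace} bound the error by
\[
N^C(1+\eps_0)^{-d/2}+N^CC^de^{-cn}+N^CC^{n+d}(d/N)^{b/12}+C^de^{-cN}.
\]
Choose $A_1$, $A_2$ and $A_3$ large, in this order, to make each of the first three terms at most $e^{-A\Lambda}/4$. Then choose $\kappa$ small enough to control the last term and to ensure $d,n\le cN$. Since $(N/d)^b\le Ne^{A_3d}$, Lemma~\ref{lem:cost} gives the cost bound.
\end{proof}

\subsection{Lower tail bound}

\begin{proposition}\label{prop:lower}
Under {\rm(H1)--(H3)}, we have $\pr\big(Y(g)<(\delta/N)^C\big)\le\delta$ for every $\delta\in(0,1)$.
\end{proposition}
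\begin{proof}
Write $Y=Y(g)$ and $\Near=\E_\nu[gg'ww'e^{\eps_0|\Gamma|}\one_\cN]$. The conditions give
\[
\E[Y\one_\cE]\ge\E_\nu g-\pr^*(\cE^c)\max g\ge\tfrac12N^{-C_0},\qquad\E[Y^2\one_\cE]\le2N^{C_0},\qquad\E\Near\le N^{C_0}.
\]
By the Paley--Zygmund and Markov inequalities, there is a set $\mathcal D\subseteq\cE$ of probability at least $N^{-C}$ on which $Y\ge N^{-C}$ and $\Near\le N^C$.

The function $\log Y$ is convex in $\sg$. Its squared gradient is the average of $\Gamma$ with respect to the weights $gg'ww'/Y^2$. Using Jensen's inequality on near pairs, we obtain on $\mathcal D$
\[
|\nabla\log Y|^2\le\eps_0^{-1}\log\Big(1+\frac\Near{Y^2}\Big)+C_0N\frac\Far{Y^2}\le C\log N .
\]
Convexity now gives $\log Y(\sg)\ge-C\log N-C\sqrt{\log N}\operatorname{dist}(\sg,\mathcal D)$ for all $\sg$. By Gaussian isoperimetry, this distance is at most $C\sqrt{\log N}+\sqrt{2\log(1/\delta)}$ with probability at least $1-\delta$.
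\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:sk} and~\ref{thm:mixed}]
For SK, Proposition~\ref{prop:skH} assigns a radius $\varrho$ to every reference point. Finitely many of the resulting neighborhoods cover $\{(\beta,|h|):(\beta,h)\in\mathcal K\}$, so it suffices to treat one of them. For mixed models, omit the centering from Algorithm~\ref{alg}, and replace $F(m)$ by the logarithm of the explicit factor in \eqref{eq:mixedid}.

If $N<N_0$ or $\Lambda\ge\kappa N$, enumeration is exact and costs $N^C2^N\le Ce^{C\Lambda}$. Otherwise, the centering takes polynomial time and Proposition~\ref{prop:ms} bounds the remaining cost by $e^{C\Lambda}$. It remains to prove \eqref{eq:goal} in this second case.

By Proposition~\ref{prop:lower}, there is a constant $C_3$ such that $Y(g)\ge e^{-C_3\Lambda}$ outside probability $\delta/4$. Apply Proposition~\ref{prop:ms} with $A=C_3+4$. Chebyshev's inequality gives
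\[
|T-Y(g)\one_\cE|\le\tfrac14\eps e^{-C_3\Lambda}
\]
outside probability $\delta/4$. For small $\kappa$, the exceptional events in Propositions~\ref{prop:skH} and~\ref{prop:mixedH} have total probability at most $\delta/2$, and the error in \eqref{eq:restrict} is at most $\eps/2$.

Outside all these events, $\cE$ occurs and $|T/Y(g)-1|\le\eps/4$. Thus $T>0$ and $|\log T-\log Y(g)|\le\eps/2$. Together with \eqref{eq:identity} and \eqref{eq:restrict}, or with \eqref{eq:mixedid}, this gives $|\widehat L-\log Z_N|\le\eps$.
\end{proof}

\end{document}
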